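\documentclass{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dto}{\dashrightarrow}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Num}{N}
\DeclareMathOperator{\vol}{vol}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Regularization by blow-ups and the parity of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in odd dimension no manifold obtained from projective space by blowing up smooth centers carries a primitive automorphism of positive entropy. The same holds for blow-ups of any Fano manifold, and this last statement fails in every even dimension. More precisely, consider a primitive birational map with first dynamical degree $\lambda>1$, no iterate of which is biregular. If it can be regularized by such blow-ups, then the dimension is an even number $2n$, the dynamical degrees are $1,\lambda,\dots,\lambda^n,\dots,\lambda,1$, and a power of $\lambda$ is a Salem number or a quadratic unit. In the other direction, we show that on a Calabi--Yau pair every pseudo-automorphism with the same degree growth is regularizable.
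\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Regularizing birational maps}.
Let $f\colon X\dto X$ be a birational self-map of a complex projective variety of dimension $N\ge2$. It is \emph{regularizable} if it is birationally conjugate to an automorphism of a projective variety. Given an ample class $H$, set $\deg_k(f)=(f^*H)^k\cdot H^{N-k}$, the product being computed on the graph of $f$. The dynamical degrees $\lambda_k(f)=\lim_m\deg_k(f^m)^{1/m}$ are invariant under birational conjugacy, and so is each sequence $\deg_k(f^m)$ up to a bounded factor, see~\cite{DS05,Dan20}. An automorphism has positive entropy exactly when $\lambda_1>1$.

Products of surface automorphisms give regularizable maps in all large dimensions. To set such constructions aside, one follows Zhang~\cite{Zha09} and calls $f$ \emph{primitive} if there is no dominant rational map $X\dto B$ with $0<\dim B<N$ along which $f$ descends to a birational self-map of $B$.

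Favre and Kuznetsova~\cite{FK23} ask which dynamical properties ensure or forbid regularizability, and give answers for families of abelian varieties. They point out that few regularizable Cremona transformations are known in dimension at least $3$, and that general constraints on their dynamical degrees are lacking in higher dimension. The most direct way to regularize a map is to blow up smooth centers one after another. Here is the background on this method.
\begin{enumerate}
\item Many blow-ups of $\PP^2$ carry automorphisms of positive entropy~\cite{McM07}. Their dynamical degrees are Salem numbers or quadratic units~\cite{DF01}. Conversely, a surface map whose dynamical degree is a Salem number is regularizable~\cite{BC16}.
\item Bedford asked whether an iterated blow-up of $\PP^3$ can carry an automorphism of positive entropy, see~\cite{Les18} and the survey~\cite{Bed14}. Truong~\cite{Tru17} excluded many configurations of centers.
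\item Bayraktar and Cantat~\cite{BC13} proved that blow-ups of $\PP^N$ have no such automorphism when all centers have dimension less than $N/2-1$.
\item Lesieutre~\cite{Les18} treated arbitrary smooth centers when $N=3$: on an iterated blow-up of $\PP^3$, every automorphism of positive entropy has an iterate which is not primitive. Thus the rational threefold of Oguiso and Truong~\cite{OT15} is not such a blow-up.
\end{enumerate}
We treat arbitrary smooth centers in all dimensions. The outcome depends on the parity of $N$.

\medskip

\noindent{\bf Blow-ups and parity}.
We say that $f$ has \emph{surface-like degrees} if $N=2n$ is even, $\lambda:=\lambda_1(f)>1$,
\[
\deg_k(f^m)\asymp\lambda^{m\min\{k,N-k\}}\qquad(0\le k\le N,\ m\to+\infty),
\]
and some power of $\lambda$ is a Salem number or a quadratic unit. The map $h\times\dots\times h$ has this property for any surface automorphism $h$ of positive entropy. Oguiso~\cite{Ogu09} found the same dynamical degrees for automorphisms of hyperk\"ahler manifolds.

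\begin{Theorem}\label{thm:main}
Let $f$ be a primitive birational self-map of a projective manifold $X_0$ with $\lambda_1(f)>1$. Suppose that $f$ lifts to an automorphism after a finite sequence of blow-ups with smooth centers. Then either an iterate of $f$ is already an automorphism of $X_0$, or $f$ has surface-like degrees. In the second case $\dim X_0$ is even.
\end{Theorem}

No assumption is made on the dimensions of the centers, on the multiplicity of the eigenvalue $\lambda_1$, or on the other dynamical degrees. In particular, the existence of a strictly dominant dynamical degree is part of the conclusion.

\begin{Corollary}\label{cor:parity}
Let $N\ge2$. There exists an iterated blow-up of an $N$-dimensional Fano manifold along smooth centers that carries a primitive automorphism of positive entropy if and only if $N$ is even.

In particular, when $N$ is odd, no primitive Cremona transformation of $\PP^N$ with $\lambda_1>1$ can be regularized by blowing up smooth centers.
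\end{Corollary}

We deduce Theorem~\ref{thm:main} from a statement on the minimal model program (MMP). If an extremal ray is periodic under an automorphism, then an iterate of this automorphism acts biregularly on the output of the corresponding step. We call a sequence of steps \emph{equivariant} if each of the successive rays is periodic.

\begin{Theorem}\label{thm:mmp}
Let $f$ be a primitive automorphism of a $\QQ$-factorial klt projective variety $X$ of dimension $N$ with $\lambda_1(f)>1$. Let $X\dto Y$ be an equivariant, possibly empty, sequence of flips and divisorial contractions of the MMP, and let $\pi\colon Y\to Y'$ be the contraction of a $K_Y$-negative extremal ray.
\begin{enumerate}
\item The map $\pi$ is birational.
\item If $\pi$ contracts a divisor $E$ and its ray is not periodic, then $f$ has surface-like degrees and $\dim\pi(E)=N-2$.
\end{enumerate}
\end{Theorem}

Hence in odd dimension only a flip can break the equivariance of the MMP. For $N=3$, Theorems~\ref{thm:main} and~\ref{thm:mmp} are essentially due to Lesieutre~\cite{Les18}, whose work is the model for ours. He uses the classification of threefold contractions and restricts nef eigenclasses to ruled surfaces.

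Our proof needs no classification. Let $R$ be a curve contracted by $\pi$. The starting point is that the polynomial $x\mapsto x^{N-1}\cdot E$ on the N\'eron--Severi space is divisible by the linear form $x\mapsto x\cdot R$. Take nef eigenclasses $\theta_+$ and $\theta_-$ for $f$ and $f^{-1}$. A linear relation among the translates of $R$ produces a movable curve class, and bend-and-break then shows that both $\theta_\pm$ are positive on $R$ (Proposition~\ref{prop:movable}). We may thus assume that $\theta_+-\theta_-$ is pulled back from $Y'$. Its last non-zero power agrees up to sign with that of $\theta_++\theta_-$, and this forces the latter class to be big. Differentiating the factorization at $\theta_+-\theta_-$ then expresses $R$ through three quadratic forms to which the Hodge index theorem applies. Finally the inequality $K_Y\cdot R<0$ gives the parity, and the rationality of $R$ gives the Salem property (Proposition~\ref{prop:key}).

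\medskip

\noindent{\bf A converse for pseudo-automorphisms}.
A \emph{pseudo-automorphism} is a birational self-map that is an isomorphism in codimension $1$. The main question of~\cite{FK23} is when such a map is regularizable. Obstructions are given there and in~\cite{BCK14,Kuz22,Kuz26}. We give a sufficient condition that involves only degrees.

\begin{Theorem}\label{thm:converse}
Let $(X,\Delta)$ be a $\QQ$-factorial klt projective pair of dimension $N=p+q$, with $p,q\ge1$ and $K_X+\Delta\equiv0$. Let $f$ be a pseudo-automorphism of $X$ such that $\lambda_p(f)>1$ and
\[
\deg_1(f^m)^p+\deg_1(f^{-m})^q=O(\lambda_p(f)^m)\qquad(m\to+\infty).
\]
Then $f$ is regularizable. In particular, every pseudo-automorphism of $X$ with surface-like degrees is regularizable.
\end{Theorem}

Log-concavity always gives $\lambda_p\le\lambda_1(f)^p$ and $\lambda_p\le\lambda_1(f^{-1})^q$. The hypothesis says that both are equalities, and that the growth of $\deg_1(f^{\pm m})$ has no polynomial factor. The map need not be primitive, nor preserve $\Delta$. When $X$ is a Calabi--Yau manifold, all its birational self-maps are pseudo-automorphisms.

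To prove Theorem~\ref{thm:converse}, we follow the positive part of the Zariski decomposition along a segment joining two eigenclasses. It is a concave function which is self-similar under $f$. The hypothesis forces it to be affine, so that the whole open segment has a single ample model.

\medskip

\noindent{\bf Further remarks}.
Our method says nothing about non-periodic flips. Such flips do occur: by Theorem~\ref{thm:mmp}, any MMP leading from the Oguiso--Truong threefold to a Mori fiber space meets one. We therefore do not settle Oguiso's problem~\cite{Ogu14} on the existence of primitive automorphisms on arbitrary rational manifolds. We also do not determine which even-dimensional Fano manifolds can appear in Corollary~\ref{cor:parity}. Our examples start from $(\PP^2)^n$.

\medskip

\noindent{\bf Plan of the paper}.
In \S\ref{sec:eigen} we study products of nef eigenclasses and draw two consequences of primitivity. Theorems~\ref{thm:main} and~\ref{thm:mmp} are proved in \S\ref{sec:contr}. The examples that complete Corollary~\ref{cor:parity} are given in \S\ref{sec:examples}. Section~\ref{sec:pseudo}, which contains the proof of Theorem~\ref{thm:converse}, does not depend on the other results.

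\section{Nef eigenclasses of automorphisms}\label{sec:eigen}

All varieties are normal, projective and defined over $\CC$. We write $u_m\asymp v_m$ when $u_m/v_m$ is bounded above and below by positive constants.

\subsection{Intersection numbers}\label{sec:inter}
Let $\Num^1(X)$ be the real N\'eron--Severi space of a variety $X$ of dimension $N$, and fix an ample class $H$. We write $\alpha\le\beta$ when $\beta-\alpha$ is pseudo-effective. Intersection numbers of nef classes are monotone in each factor for this order.

A product $\Theta$ of $k$ nef classes is \emph{null} if $\Theta\cdot H^{N-k}=0$. By monotonicity one may replace $H$ here by any nef and big class. Since ample classes span $\Num^1(X)$, a null product has zero intersection with any $N-k$ classes.

The numerical dimension $\nu(\theta)$ of a nef class is the largest $k$ such that $\theta^k$ is not null. For a subvariety $Z$ we define $\nu(\theta|_Z)$ on the normalization of $Z$. Numerical dimensions are unchanged by birational pull-back.

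We use the Hodge index theorem in the following form. If $\Omega$ is a product of $N-2$ nef classes, then the symmetric form $(x,y)\mapsto x\cdot y\cdot\Omega$ has at most one positive eigenvalue. In particular, a totally isotropic subspace has dimension at most $1$ modulo the kernel.

Let $g$ be an automorphism of $X$. An \emph{eigenpair} for $g$ is a pair of non-zero nef classes $\theta_\pm$ such that
\begin{equation}\label{eq:eigen}
g^*\theta_+=a\,\theta_+,\qquad g^*\theta_-=b^{-1}\theta_-,\qquad a,b>1.
\end{equation}
We then always write $\theta=\theta_++\theta_-$. If $\lambda_1(g)>1$, then also $\lambda_1(g^{-1})>1$ because $\det g^*=\pm1$. In that case the Perron--Frobenius theorem applied to the nef cone gives an eigenpair with $a=\lambda_1(g)$ and $b=\lambda_1(g^{-1})$.

\subsection{Products of two eigenclasses}
The next lemma is a variant of an argument of Dinh and Sibony~\cite{DS04}.

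\begin{lemma}\label{lem:monomial}
Let $\theta_\pm$ be an eigenpair, and set $\nu=\nu(\theta)$. There is exactly one pair $(p,q)$ with $p+q=\nu$ such that $\theta_+^p\theta_-^q$ is not null. If $\nu=N$, then $a^p=b^q$, both $p$ and $q$ are positive, and $\theta_+^{p+1}$ and $\theta_-^{q+1}$ are null.
\end{lemma}

\begin{proof}
Such a pair exists since $\theta^\nu$ is not null. If $\nu=N$, the invariance of the positive number $\theta_+^p\theta_-^q$ under $g$ gives $a^p=b^q$. This determines $(p,q)$ and shows $p,q\ge1$. It follows that $\theta_+^{p+1}\theta^{q-1}=\theta_-^{q+1}\theta^{p-1}=0$, which proves the last claim since $\theta$ is big.

Suppose $\nu<N$. For ample classes $A_1,\dots,A_{N-\nu}$, put
\[
u_i=\theta_+^i\,\theta_-^{\nu-i}\,A_1\cdots A_{N-\nu}.
\]
By the Khovanskii--Teissier inequalities, $(u_i)$ is a limit of positive log-concave sequences, so its support is an interval. Assume that $u_i$ and $u_{i+1}$ are both positive. Consider the form defined by $\Omega=\theta_+^i\theta_-^{\nu-1-i}A_2\cdots A_{N-\nu}$. As $\theta^{\nu+1}$ is null, the span of $\theta_+$ and $\theta_-$ is totally isotropic. These two classes are thus proportional modulo the kernel, so that $u_{i+1}/u_i$ does not depend on $A_1$. By symmetry it depends on none of the $A_j$. But replacing every $A_j$ by $g^*A_j$ divides this ratio by $ab>1$, a contradiction.
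\end{proof}

\subsection{Consequences of primitivity}
Every intermediate field of $\CC(X)/\CC$ is finitely generated. Hence $f$ is primitive if and only if each intermediate field $\mathcal K$ with $f^*\mathcal K=\mathcal K$ has transcendence degree $0$ or $N$.

\begin{proposition}\label{prop:primitive}
Let $f$ be a primitive automorphism of a $\QQ$-factorial variety $X$, and let $\theta_\pm$ be an eigenpair.
\begin{enumerate}
\item Both $\theta_+$ and $\theta_-$ are positive on every covering family of curves.
\item If $X$ is uniruled and $E\subset X$ is a non-periodic prime divisor, then $\nu(\theta|_E)\ge\min\{\nu(\theta),N-1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We use the nef reduction $X\dto T$ of $\theta_+$, see~\cite{BCE02}, and~\cite{Leh14} for real classes. This rational fibration contracts a curve $C$ through a very general point if and only if $\theta_+\cdot C=0$. It is unique up to birational equivalence, and $T$ is a point only when the class is zero. Since $f$ preserves the set of $\theta_+$-trivial curves, it descends to $T$. By primitivity $\dim T=N$, which is the claim. The same applies to $\theta_-$.

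(2) The map $f$ descends to the Albanese image of a resolution of $X$. This image has dimension less than $N$ because $X$ is uniruled, so it is a point. Numerical and $\QQ$-linear equivalence of $\QQ$-divisors therefore agree on $X$.

The divisors $E_j=f^{-j}(E)$, $j\in\ZZ$, are pairwise distinct. A linear relation between their classes gives a non-constant rational function whose divisor is supported on finitely many of them. The pull-backs of this function by all powers of $f$ generate an invariant field, which must have transcendence degree $N$. Thus $N$ algebraically independent functions have their poles on a finite sum $D=\sum_{|j|\le k}E_j$, and $D$ is big.

Set $l=\min\{\nu(\theta),N-1\}$. Since $D\ge\varepsilon H$ for some $\varepsilon>0$, we have $\theta^lH^{N-1-l}D>0$. Hence $\nu(\theta|_{E_j})\ge l$ for some $j$. Now $f^{j*}\theta$ is a combination of $\theta_+$ and $\theta_-$ with positive coefficients, so it has the same numerical dimension as $\theta$ on any subvariety. We get $\nu(\theta|_E)=\nu(f^{j*}\theta|_{E_j})\ge l$.
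\end{proof}

\section{Automorphisms and divisorial contractions}\label{sec:contr}

In \S\S\ref{sec:periodic}--\ref{sec:key}, we let $g$ be an automorphism of a $\QQ$-factorial klt variety $Y$ of dimension $N$. We let $\pi\colon Y\to Y'$ be the contraction of a $K_Y$-negative extremal ray, spanned by a curve $R$. By the contraction theorem~\cite[Theorem~3.7]{KM98},
\begin{equation}\label{eq:perp}
\pi^*\Num^1(Y')=R^\perp:=\{x\in\Num^1(Y)\mid x\cdot R=0\}.
\end{equation}
If $\pi$ is divisorial, its exceptional locus is a prime divisor, which we denote by $E$.

\subsection{Periodic rays}\label{sec:periodic}
Suppose that $\pi$ is divisorial. Since $\dim\pi(E)\le N-2$, equation~\eqref{eq:perp} gives
\begin{equation}\label{eq:vanish}
x_1\cdots x_{N-1}\cdot E=0\qquad\text{for all }x_1,\dots,x_{N-1}\in R^\perp.
\end{equation}
Consequently there is a homogeneous polynomial $Q$ of degree $N-2$ on $\Num^1(Y)$ such that
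\begin{equation}\label{eq:factor}
x^{N-1}\cdot E=(x\cdot R)\,Q(x).
\end{equation}
The first part of the next lemma is in the spirit of Wi\'sniewski's bound on the number of fiber type contractions~\cite{Wis91}.

\begin{lemma}\label{lem:periodic}
\begin{enumerate}
\item If $\pi$ is of fiber type, or if it is divisorial and $E$ is periodic, then the ray of $R$ is periodic.
\item If the ray of $R$ is periodic, then $\theta_+\cdot R=\theta_-\cdot R=0$ for every eigenpair.
\end{enumerate}
\end{lemma}

\begin{proof}
In the divisorial case an iterate of $g$ preserves the non-zero polynomial $x^{N-1}\cdot E$, hence permutes its finitely many linear factors. By~\eqref{eq:factor}, one of them is $x\cdot R$. In the fiber type case one argues in the same way with $x^N$, which vanishes on $R^\perp$. This proves (1).

If $g^k$ preserves the ray, then it fixes the primitive integral class on it. Hence $\theta_\pm\cdot R=g^{k*}\theta_\pm\cdot R$, and (2) follows from~\eqref{eq:eigen}.
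\end{proof}

\subsection{Non-periodic exceptional divisors}

\begin{proposition}\label{prop:movable}
Suppose that $\pi$ is divisorial and that $E$ is not periodic. Then $Y$ is uniruled. Moreover, if a nef eigenclass $\eta$ of $g^*$ satisfies $\eta\cdot R=0$, then $Y$ has a covering family of $\eta$-trivial rational curves.
\end{proposition}

\begin{proof}
We allow $\eta=0$, so that the first claim is a special case of the second. Put $E_j=g^{-j}(E)$ and $R_j=g^{-j}(R)$. The divisor $E_j$ is covered by curves in the ray of $R_j$. Therefore $G\cdot R_j\ge0$ for every prime divisor $G\ne E_j$.

The classes of the $R_j$ satisfy a non-trivial linear relation, which we write as
\[
\gamma:=\sum_{j\in I}c_jR_j\equiv\sum_{j\in J}c_jR_j
\]
with $I,J$ finite and disjoint and all $c_j>0$. Intersecting with an ample class shows that both sets are non-empty. A prime divisor cannot belong to both $\{E_j\}_{j\in I}$ and $\{E_j\}_{j\in J}$. One of the two expressions thus shows that it has non-negative intersection with $\gamma$. It follows that $\gamma$ is non-negative on all pseudo-effective classes. We also have $K_Y\cdot\gamma<0$ and $\eta\cdot\gamma=0$.

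Let $\mu\colon W\to Y$ be a resolution and $A$ an ample divisor on $W$. Choose $c>0$ with $(cK_Y+\mu_*A)\cdot\gamma<0$, and set $A_t=A+t\mu^*\eta$ for $t>0$. The class $cK_W+A_t$ is not pseudo-effective, since its push-forward is negative on $\gamma$. By~\cite{BDPP13}, it is negative on some covering family of curves $\Gamma$. In other words $0<A_t\cdot\Gamma<c\,(-K_W\cdot\Gamma)$. By the theorem of Miyaoka and Mori~\cite[Theorem~II.5.8]{Kol96}, a general point of $W$ then lies on a rational curve $C$ with
\[
A_t\cdot C\le 2N\,\frac{A_t\cdot\Gamma}{-K_W\cdot\Gamma}<2Nc.
\]
The bound does not depend on $t$, and the curves with $A\cdot C<2Nc$ have only finitely many numerical classes. For $t$ large enough, the inequality therefore forces $\mu^*\eta\cdot C=0$.
\end{proof}

\subsection{The eigenvalues seen by a contracted curve}\label{sec:key}

\begin{proposition}\label{prop:key}
Suppose that $\pi$ is divisorial. Let $\theta_\pm$ be an eigenpair for $g$ as in~\eqref{eq:eigen}, such that
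\[
\theta_+\cdot R>0,\qquad\theta_-\cdot R>0,\qquad\nu(\theta|_E)\ge\min\{\nu(\theta),N-1\}.
\]
Then $N=2n$ is even, $a=b$, $\theta_+^n\theta_-^n>0$, and $\dim\pi(E)=N-2$. Moreover, some power of $a$ is a Salem number or a quadratic unit.
\end{proposition}

\begin{proof}
Rescaling $\theta_\pm$ does not affect the assumptions, so we may suppose $\theta_\pm\cdot R=1$. Then
\[
M:=\theta_+-\theta_-\in R^\perp.
\]
Let $\nu=p+q$ be as in Lemma~\ref{lem:monomial}.

\smallskip
\noindent\emph{Step 1: the class $\theta$ is big.}
Suppose $\nu\le N-1$. Write an ample class as $H=A+h\theta_+$, where $h=H\cdot R$ and $A\in R^\perp$. All products of $\nu+1$ classes taken among $\theta_\pm$ are null. Together with~\eqref{eq:vanish}, this gives
\[
M^\nu H^{N-1-\nu}E=M^\nu A^{N-1-\nu}E=0.
\]
On the other hand, only one monomial of degree $\nu$ in $\theta_\pm$ is not null, so that
\[
M^\nu H^{N-1-\nu}E=(-1)^q\,\theta^\nu H^{N-1-\nu}E.
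\]
The right-hand side is non-zero because $\nu(\theta|_E)\ge\nu$. This contradiction proves $\nu=N$. By Lemma~\ref{lem:monomial}, we now have $a^p=b^q$, and $\theta_+^{p+1}$, $\theta_-^{q+1}$ are null.

\smallskip
\noindent\emph{Step 2: a formula for $R$.}
There are constants $c_1,c_2$ such that for all $s,t$,
\[
(s\theta_++t\theta_-)^{N-1}\cdot E=s^{p-1}t^{q-1}(c_1s+c_2t).
\]
This polynomial is non-zero since $\nu(\theta|_E)=N-1$. By~\eqref{eq:factor} it is divisible by $s+t$. Hence $c_1=c_2\ne0$ and $Q(s\theta_++t\theta_-)=c_1s^{p-1}t^{q-1}$. In particular $Q(M)\ne0$. Differentiating~\eqref{eq:factor} at $M$ in the direction $y$, we obtain
\begin{equation}\label{eq:R}
y\cdot R=\frac{N-1}{Q(M)}\;y\cdot M^{N-2}\cdot E\qquad\text{for all }y\in\Num^1(Y)\otimes\CC.
\end{equation}
Taking $y=H$ shows that $H\cdot M^{N-2}\cdot E\neq0$. Since $M$ is pulled back from $Y'$, we get $\dim\pi(E)=N-2$.

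\smallskip
\noindent\emph{Step 3: three quadratic forms.}
Up to null terms, $M^{N-2}$ is a linear combination of
\[
\Omega_+=\theta_+^{p-2}\theta_-^{q},\qquad\Omega_0=\theta_+^{p-1}\theta_-^{q-1},\qquad\Omega_-=\theta_+^{p}\theta_-^{q-2},
\]
where a product with a negative exponent is omitted. Let $B_+,B_0,B_-$ be the corresponding symmetric forms on $\Num^1(Y)$. Since $a^p=b^q$, the map $g^*$ multiplies them by $a^2$, $a/b$ and $b^{-2}$ respectively. We apply the Hodge index theorem on the quotient of $\Num^1(Y)$ by the kernel of each form.
\begin{itemize}
\item We have $B_+(\theta_+,\theta_+)>0$, so the orthogonal complement of $\theta_+$ is negative definite. All eigenvalues of $g^*$ on the quotient thus have modulus $a$.
\item In the same way, all eigenvalues on the quotient by $\ker B_-$ have modulus $b^{-1}$.
\item For $B_0$, the classes $\theta_\pm$ span a hyperbolic plane, whose orthogonal complement is negative definite. The eigenvalues on the quotient are $a$, $b^{-1}$, and numbers of modulus $\sqrt{a/b}$.
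\end{itemize}
By~\eqref{eq:R}, a class lying in all these kernels is orthogonal to $R$. We have therefore proved that for $y\in\Num^1(Y)\otimes\CC$ and $\tau\in\CC$,
\begin{equation}\label{eq:moduli}
g^*y=\tau y\ \text{ and }\ y\cdot R\ne0\quad\Longrightarrow\quad|\tau|\in\{a,\ b^{-1},\ \sqrt{a/b}\}.
\end{equation}

\smallskip
\noindent\emph{Step 4: parity.}
Apply~\eqref{eq:moduli} to $y=K_Y$, for which $\tau=1$. Since $a,b>1$, we get $a=b$. Then $a^p=b^q$ gives $p=q=:n$ and $N=2n$.

\smallskip
\noindent\emph{Step 5: the conjugates of $a$.}
The number $a$ is an algebraic unit because $g^*$ is an automorphism of a lattice. Its eigenspace is defined over $\QQ(a)$, and is not contained in the rational hyperplane $R^\perp$. By Galois conjugation the same holds for every conjugate $\tau$ of $a$. Hence $|\tau|\in\{a,1,a^{-1}\}$ by~\eqref{eq:moduli}.

Suppose $|\tau|=a$. We claim that $\tau/a$ is a root of unity (compare~\cite{Boy94}). Let $G$ be the Galois group of the splitting field of $a$. For a conjugate $z$ of $a$, consider the vector $\ell(z)=(\log|\sigma z|)_{\sigma\in G}$. The vectors $\ell(\tau)$, $\ell(\bar\tau)$ and $\ell(a)$ have the same euclidean norm, and $\ell(\tau)+\ell(\bar\tau)=2\ell(a)$. They are therefore equal, and the claim follows from Kronecker's theorem applied to the unit $\tau/a$.

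For a suitable $m\ge1$, all conjugates of $a^m$ other than itself thus have modulus $1$ or $a^{-m}$. Since $a^m$ is a unit, exactly one has modulus $a^{-m}$. So $a^m$ is a Salem number if it has a conjugate on the unit circle, and it is quadratic otherwise.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mmp}}
Choose an eigenpair $\theta_\pm$ for $f$ on $X$, with eigenvalues $\lambda=\lambda_1(f)$ and $\lambda_1(f^{-1})^{-1}$.

Consider the first step of $X\dto Y$. An iterate of $f$ preserves its ray, so it acts on the target of the contraction, and on the flip when the contraction is small. By Lemma~\ref{lem:periodic}~(2) and~\eqref{eq:perp}, the classes $\theta_\pm$ are pull-backs of nef classes on this target. Repeating the argument, we find that an iterate $g=f^k$ acts biregularly on $Y$. We also obtain an eigenpair for $g$ on $Y$ that has the same pull-back as $\theta_\pm$ to a common resolution. We denote it again by $\theta_\pm$. By Proposition~\ref{prop:primitive}~(1), both classes are positive on every covering family of curves of $Y$.

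If $\pi$ were of fiber type, then Lemma~\ref{lem:periodic} would give $\theta_+\cdot R=0$, while curves in the ray of $R$ cover $Y$. This proves (1).

Suppose now that $\pi$ contracts a divisor $E$ and that its ray is not periodic. By Lemma~\ref{lem:periodic}~(1), $E$ is not periodic. Proposition~\ref{prop:movable} shows that $Y$ is uniruled and that $\theta_\pm\cdot R>0$. The strict transform $\tilde E\subset X$ of $E$ is a non-periodic prime divisor, so Proposition~\ref{prop:primitive}~(2) gives
\[
\nu(\theta|_E)=\nu(\theta|_{\tilde E})\ge\min\{\nu(\theta),N-1\}.
\]
We may thus apply Proposition~\ref{prop:key}, with $a=\lambda^k$. It shows that $N=2n$, that $\dim\pi(E)=N-2$, and that a power of $\lambda$ is a Salem number or a quadratic unit. It also shows that on $X$ we have $f^*\theta_\pm=\lambda^{\pm1}\theta_\pm$ and $\theta_+^n\theta_-^n>0$.

In particular $\theta$ is nef and big, so that $C^{-1}\theta\le H\le C\theta$ for some $C>1$. All monomials of degree $N$ in $\theta_\pm$ other than $\theta_+^n\theta_-^n$ vanish. By monotonicity,
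\[
\deg_j(f^m)\asymp(\lambda^m\theta_++\lambda^{-m}\theta_-)^j\cdot\theta^{N-j}
=(\theta_+^n\theta_-^n)\sum_i\binom ji\binom{N-j}{n-i}\lambda^{m(2i-j)}.
\]
The leading term corresponds to $i=\min\{j,n\}$ and has order $\lambda^{m\min\{j,N-j\}}$. Hence $f$ has surface-like degrees. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $X=X_l\to\dots\to X_1\to X_0$ be the sequence of blow-ups. We may assume that each center is connected and has codimension at least $2$. Each arrow is then the divisorial contraction of a $K$-negative extremal ray. If the sequence is equivariant, an iterate of $f$ is an automorphism of $X_0$. Otherwise we apply Theorem~\ref{thm:mmp}~(2) to the first arrow whose ray is not periodic. \qed

\begin{remark}
Suppose that $f$ is a pseudo-automorphism of $X_0$, primitive or not, that lifts to an automorphism of $X$. Then it permutes the exceptional divisors of $X\to X_0$, and Lemma~\ref{lem:periodic}~(1) shows that the sequence is equivariant. So an iterate of $f$ is already biregular on $X_0$.
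\end{remark}

\section{Examples in even dimension}\label{sec:examples}

\subsection{Twisted products}
By~\cite{McM07}, there is a blow-up $S$ of $\PP^2$ at ten points with an automorphism $h$ whose dynamical degree is Lehmer's number $\lambda_L$. This is a Salem number of degree $10$, and so are all its powers. We need two properties of $h$.
\begin{itemize}
\item Its periodic points are Zariski dense, because $\lambda_1(h)>1$, see~\cite{Xie15}.
\item No iterate of $h$ preserves a foliation. Indeed, by Cantat and Favre~\cite[Th\'eor\`eme~3.1]{CF03}, a surface automorphism of positive entropy that preserves a foliation is birationally conjugate to a finite quotient of an automorphism of a two-dimensional complex torus. Its dynamical degree then has degree at most $6$.
\end{itemize}

\begin{proposition}\label{prop:example}
For every $n\ge1$, the automorphism
\[
F(x_1,\dots,x_n)=(h(x_n),x_1,\dots,x_{n-1})
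\]
of $S^n$ is primitive, and $\lambda_1(F)=\lambda_L^{1/n}$.
\end{proposition}

\begin{proof}
We have $F^n=h\times\dots\times h$, which gives the dynamical degree. Suppose that $F$ descends along a dominant rational map $S^n\dto B$. The tangent spaces to the fibers define an $F$-invariant rational section $\mathcal F$ of a Grassmann bundle of $T_{S^n}$. Let $U$ be its domain of definition.

Pick a point $y\in S^{n-1}$ whose coordinates are $h$-periodic and such that $S\times\{y\}$ meets $U$. An iterate of $F^n$ preserves $S\times\{y\}$, and acts semi-linearly on the $\CC(S)$-vector space of rational sections of $T_{S^n}|_{S\times\{y\}}$. This space is an invariant direct sum $V_1\oplus V_2$, where $V_1$ consists of the rational vector fields of $S$ and $V_2=T_yS^{n-1}\otimes\CC(S)$.

The space $V_1$ has dimension $2$ and no invariant line, as such a line would be an invariant foliation. The action on $V_2$ is given by a constant matrix, so it preserves a complete flag. Thus $V_1$ and $V_2$ have no composition factor in common, and every invariant subspace is the sum of its intersections with them. It follows that along $S\times\{y\}$, the distribution $\mathcal F$ either contains the tangent space of the first factor or projects to zero on it.

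Both conditions are closed, and the points $y$ are Zariski dense. Hence one of the two conditions holds on all of $U$. Since $F$ permutes the factors cyclically, the same condition holds for every factor. We conclude that $\mathcal F=T_{S^n}$ or $\mathcal F=0$, that is, $\dim B\in\{0,2n\}$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:parity}}
An automorphism of a Fano manifold preserves the ample class $-K$, so it has $\lambda_1=1$. By Theorem~\ref{thm:main}, a blow-up as in the statement must therefore have even dimension. Conversely, $S^n$ is obtained from $(\PP^2)^n$ by blowing up smooth centers of codimension $2$, and Proposition~\ref{prop:example} provides the required automorphism. \qed

\section{Pseudo-automorphisms with maximal degree growth}\label{sec:pseudo}

Throughout this section, $(X,\Delta)$ and $f$ are as in Theorem~\ref{thm:converse}.

\subsection{Positive parts}
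By a \emph{b-class} we mean a class in $\Num^1(W)$ for some resolution $W\to X$, identified with its pull-backs to higher models. Intersection numbers, nefness, bigness and the order $\le$ make sense for b-classes. They are preserved by the natural pull-back action $f^*$. We write $f_X^*$ for the action of $f$ on $\Num^1(X)$ by strict transform. Since $f$ is an isomorphism in codimension $1$, the class $(f_X^*)^mD$ is the push-forward to $X$ of the b-class $f^{m*}D$.

Let $D\in\Num^1(X)$ be big, and represent it by an effective divisor. For small $\varepsilon>0$ the pair $(X,\Delta+\varepsilon D)$ is klt, and its log canonical class is $\varepsilon D$. By~\cite{BCHM10}, the class $D$ thus has an ample model $X\dto Y_D$. Let $P(D)$ be the b-class defined by the ample image of $D$ on $Y_D$. It is nef and big. On any resolution dominating $Y_D$, it is the positive part of the pull-back of $D$ in the sense of Nakayama~\cite[Chapter~III]{Nak04}. The map $P$ is positively homogeneous and has the following properties:
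\begin{enumerate}
\item[(P1)] $P(D)+P(D')\le P(D+D')$ when $D$ and $D'$ are big;
\item[(P2)] $P(D)\le P(D+D')$ when $D$ is big and $D'$ is pseudo-effective;
\item[(P3)] $f^*P(D)=P(f_X^*D)$.
\end{enumerate}
The first two follow from the subadditivity of negative parts. For the third, note that $f^*D$ and $f_X^*D$ differ by a divisor which is exceptional for both projections of the graph of $f$. Adding effective exceptional divisors to a pull-back does not change its positive part.

We also need the Diskant inequality~\cite[Theorem~F]{BFJ09}. If $\alpha,\beta$ are nef and big and $s$ is the largest number with $s\beta\le\alpha$, then
\begin{equation}\label{eq:diskant}
(\alpha^{N-1}\beta)^{\frac N{N-1}}-(\alpha^N)(\beta^N)^{\frac1{N-1}}\ge\Bigl((\alpha^{N-1}\beta)^{\frac1{N-1}}-s\,(\beta^N)^{\frac1{N-1}}\Bigr)^N\ge0.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:converse}}
Write $\lambda_p=\lambda_p(f)$, and set $a=\lambda_p^{1/p}$, $b=\lambda_p^{1/q}$ and $\kappa=ab>1$. Degrees are submultiplicative up to a constant~\cite{DS05,Dan20}, so there is $c>0$ such that
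\begin{equation}\label{eq:lower}
\deg_p(f^m)\ge c\,\lambda_p^m\qquad\text{for all }m\ge0.
\end{equation}

\smallskip
\noindent\emph{Step 1: two eigenclasses with a big sum.}
Put $h_m=(f_X^*)^mH$. These classes are pseudo-effective and satisfy $h_m\cdot H^{N-1}=\deg_1(f^m)$. By hypothesis the sequences $a^{-m}h_m$ and $b^{-m}h_{-m}$, $m\ge0$, are therefore bounded. Their Ces\`aro means converge to pseudo-effective classes $D_+$ and $D_-$ with $f_X^*D_+=aD_+$ and $f_X^*D_-=b^{-1}D_-$.

Volumes do not decrease under push-forward. Hence for $m,l\ge0$,
\[
\vol(a^{-m}h_m+b^{-l}h_{-l})\ge(a^{-m}f^{m*}H)^p\,(b^{-l}f^{-l*}H)^q=\lambda_p^{-m-l}\deg_p(f^{m+l})\ge c.
\]
The function $\vol^{1/N}$ is continuous, and concave on the big cone. Averaging over $m$ and $l$ gives $\vol(D_++D_-)\ge c$.

We may thus define $P_t=P(D_++tD_-)$ for $t>0$. By (P1)--(P3), the map $t\mapsto P_t$ is concave and non-decreasing, the map $t\mapsto P_t/t$ is non-increasing, and
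\begin{equation}\label{eq:selfsim}
f^*P_t=a\,P_{t/\kappa}.
\end{equation}

\smallskip
\noindent\emph{Step 2: intersection numbers at the two ends.}
Set $\alpha_\varepsilon=P_\varepsilon$ and $\beta_\delta=\delta P_{1/\delta}$. Both families are non-increasing as the parameter decreases to $0$. So the limits
\[
v_i=\lim_{\varepsilon,\delta\to0}\alpha_\varepsilon^i\,\beta_\delta^{N-i},\qquad
w_i(t)=\lim_{\varepsilon,\delta\to0}P_t\cdot\alpha_\varepsilon^i\,\beta_\delta^{N-1-i}
\]
exist and are infima. By~\eqref{eq:selfsim}, we have $f^*\alpha_\varepsilon=a\,\alpha_{\varepsilon/\kappa}$ and $f^*\beta_\delta=b^{-1}\beta_{\kappa\delta}$. Using $a^p=b^q$, we get
\[
v_i=\kappa^{i-p}v_i,\qquad w_i(t)=\kappa^{i+1-p}\,w_i(t/\kappa).
\]
Hence $v_i=0$ for $i\ne p$. Moreover $v:=v_p$ is positive. Indeed, for $\varepsilon=\delta=\kappa^{-m}$ we have $\alpha_\varepsilon=a^{-m}f^{m*}P_1$ and $\beta_\delta=b^{-m}f^{-m*}P_1$. Choosing $\rho>0$ with $P_1\ge\rho H$, we deduce from~\eqref{eq:lower} that $v\ge\rho^Nc$.

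The function $w_i$ is non-negative and non-decreasing, and $w_i(t)/t$ is non-increasing. The scaling relation thus forces $w_i=0$ unless $i\in\{p-1,p\}$. It also forces $w_{p-1}(t)$ and $w_p(t)/t$ to be constant. Letting $t\to0$ in the first and $t\to\infty$ in the second, we find
\begin{equation}\label{eq:w}
w_{p-1}(t)=v,\qquad w_p(t)=tv.
\end{equation}

\smallskip
\noindent\emph{Step 3: the map $t\mapsto P_t$ is affine.}
Fix $t>0$, and consider the nef and big b-class $L_{\varepsilon,t}=\alpha_\varepsilon+t\beta_\varepsilon$. By (P1) and (P2),
\begin{equation}\label{eq:upper}
L_{\varepsilon,t}\le P\bigl((1+t\varepsilon)D_++(t+\varepsilon)D_-\bigr)\le\bigl(1+\varepsilon(t+t^{-1})\bigr)P_t.
\end{equation}
By Step 2, and in particular~\eqref{eq:w}, we have
\[
\lim_{\varepsilon\to0}L_{\varepsilon,t}^N=\binom Np t^qv=\lim_{\varepsilon\to0}L_{\varepsilon,t}^{N-1}\cdot P_t.
\]
This common limit is positive. It is at most $P_t^N$ by~\eqref{eq:upper}, and at least $P_t^N$ by the Khovanskii--Teissier inequality $(L^{N-1}P)^N\ge(L^N)^{N-1}(P^N)$. So it equals $P_t^N$. We now apply~\eqref{eq:diskant} with $\alpha=L_{\varepsilon,t}$ and $\beta=P_t$. The left-hand side tends to $0$, which gives
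\begin{equation}\label{eq:below}
L_{\varepsilon,t}\ge(1-o(1))\,P_t\qquad(\varepsilon\to0).
\end{equation}

Let $t=ut_1+(1-u)t_2$ with $0<u<1$. Since $L_{\varepsilon,t}$ is affine in $t$, the inequalities~\eqref{eq:upper} and~\eqref{eq:below} yield
\[
P_t\le(1+o(1))\bigl(uP_{t_1}+(1-u)P_{t_2}\bigr).
\]
These three classes live on one fixed model, whose pseudo-effective cone is closed and contains no line. Letting $\varepsilon\to0$ and using concavity, we obtain $P_t=uP_{t_1}+(1-u)P_{t_2}$.

\smallskip
\noindent\emph{Step 4: the regular model.}
Let $t\ne t_1$ be positive, and choose $t_2>0$ such that $t$ lies strictly between $t_1$ and $t_2$. By Step 3, every curve in a common resolution on which $P_t$ vanishes is also $P_{t_1}$-trivial. By symmetry the converse holds too. The morphisms from this resolution to the ample models of $D_++tD_-$ and $D_++t_1D_-$ thus contract the same curves. All the classes $D_++tD_-$ therefore have the same ample model $Y$.

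By~\eqref{eq:selfsim}, the birational self-map of $Y$ induced by $f$ pulls back the b-class $P_1$ to $aP_{1/\kappa}$. Both are defined by ample classes on $Y$. The two projections from a resolution of its graph then contract the same curves, so this map is an automorphism of $Y$. \qed

\end{document}
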